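\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\CC}{\mathbf C}
\newcommand{\Oct}{\mathbb O}
\newcommand{\Hk}{\mathcal H}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Golden gates on compact $G_2$ and $\SO(8)$}
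\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The classical golden gates are finite subsets of $\PU(2)$ whose words cover the group at an essentially optimal rate and can be found efficiently. We construct golden gates on the compact exceptional group $G_2$ and on $\SO(8)$, using the integral octonions. The Ramanujan bound fails for these groups. We replace it by a density theorem in the weight aspect, which we prove for $\SO(8)$ and carry over to $G_2$ by triality. We also give an approximation algorithm whose running time is proved without heuristic assumptions, and we determine the generic Diophantine exponent of the corresponding $p$-arithmetic groups.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The words in a well-chosen finite set of rotations fill out $\SO(3)\simeq\PU(2)$ almost as quickly as volume permits. Such sets were built from integral quaternions by Lubotzky, Phillips and Sarnak \cite{LPS}. They also come with efficient algorithms, and Sarnak \cite{Sar} named them golden gates. Their covering property rests on the Ramanujan bound, as we recall in Section~\ref{sec:classical}. That bound usually fails in higher rank, and it is an open problem to decide which compact Lie groups have golden gates.

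Evra and Parzanchevski \cite{EP} formulated the notion for general compact groups and treated $\PU(3)$. Dalal, Evra and Parzanchevski \cite{DEP} treated some larger projective unitary groups. All of these groups have type $A$, and we know of no earlier example of another type. Here we solve the problem for the exceptional group $G_2$ and for $\SO(8)$.

\subsection{Golden gates}
Let $L$ be a compact connected Lie group of dimension $d$, with its Haar probability measure and a bi-invariant Riemannian metric. Write $B(g,r)$ for the ball of radius $r$ about $g$. For a finite set $S\subseteq L$, let $S^{[\ell]}$ be the set of products of at most $\ell$ elements of $S$, and put $N_\ell=|S^{[\ell]}|$.

\begin{definition}[cf.\ \cite{PS,EP,DEP}]\label{def:golden}
The set $S$ is a \emph{golden gate set} if it has the following properties.
\begin{enumerate}
\item \emph{Growth.} The number $N_\ell$ grows exponentially.
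\item \emph{Covering.} For some constant $c$, the balls of volume $(\log N_\ell)^c/N_\ell$ centered at the points of $S^{[\ell]}$ cover all of $L$ except a set whose measure tends to $0$.
\item \emph{Navigation.} A polynomial time algorithm writes a given element of $\langle S\rangle$ as a shortest word in $S$.
\item \emph{Approximation.} There are a constant $C$ and a randomized algorithm which, given $g$, $r$ and $\ell\geq1$ such that $B(g,r)$ meets $S^{[\ell]}$, returns a point of $B(g,r)\cap S^{[C\ell]}$. Its expected running time is polynomial in $\ell$ and $\log(1/r)$.
\end{enumerate}
\end{definition}
The usual definition allows the analysis in (4) to be heuristic. We will not need that allowance.

Let $\Lambda$ be Coxeter's maximal order in the definite octonions. As a lattice, it is $E_8$. Put $G=\Aut(\Lambda)$ and $H=\SO(\Lambda)$, so that $G(\R)$ is compact $G_2$ and $H(\R)=\SO(8)$. Fix an odd prime $p$ and define
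\begin{align*}
S_G&=\{\gamma\in G(\Z[1/p]) : p\gamma\Lambda\subseteq\Lambda\},\\
S_H&=\{\gamma\in H(\Z[1/p]) : [\Lambda:\Lambda\cap\gamma\Lambda]\leq p\}.
\end{align*}

\begin{theorem}\label{thm:main}
For every odd prime $p$, the set $S_G$ is a golden gate set for compact $G_2$, and $S_H$ is a golden gate set for $\SO(8)$. In both cases $N_\ell\asymp p^{6\ell}$, and the covering property holds for every $c>24$.
\end{theorem}

\subsection{A density theorem}
Let $J$ be $G$ or $H$. If $V_\lambda$ is the irreducible representation of $J(\R)$ of highest weight $\lambda$, then $M_\lambda(J)=V_\lambda^{J(\Z)}$ is the space of algebraic modular forms of weight $\lambda$ and level one. Each Hecke eigenform has a Satake parameter at $p$. We view it in $\GL(8,\CC)$ and write its spectral radius as $p^\theta$. The form is tempered at $p$ exactly when $\theta=0$. Let $M_\lambda^\theta(J)$ be the span of the eigenforms with a given $\theta$, and set
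\[
D^J_\theta(T)=\sum_{0<|\lambda|\leq T}\dim V_\lambda\cdot\dim M^\theta_\lambda(J).
\]
The Weyl dimension formula gives $D_0^J(T)\ll T^d$.

\begin{theorem}\label{thm:density}
One has
\begin{gather*}
D^H_{1/2}(T)\ll T^{17},\qquad D^H_{1}(T)\ll T^{16},\qquad D^H_{3/2}(T)\ll T^{8},\qquad D^H_{2}(T)\ll T^{8},\\
D^G_{1/2}(T)\ll T^{11},\qquad D^G_{1}(T)\ll T^{7},
\end{gather*}
and $D^J_\theta=0$ for all other $\theta>0$.
\end{theorem}

Since $d=28$ for $H$ and $d=14$ for $G$, each of these exponents is strictly less than $d(1-\theta/3)$. This inequality is a weight aspect form of the density hypothesis of Sarnak and Xue \cite{SX}. The plan of proving such an inequality from the endoscopic classification, and using it in place of the Ramanujan bound, is that of \cite{DEP}.

Two difficulties arise that are absent for unitary groups. First, $G_2$ lies outside Arthur's classification. We bound its multiplicities by comparing its trace formula with the triality-twisted trace formula of the adjoint group of $H$. Twisted endoscopy for triality was used by Gan \cite{Gan} to study the adjoint lifting of $\GL(3)$; see also \cite{TET} for weak lifts. What we need is an identity at level one whose coefficients are bounded independently of the weight. Second, the cusp forms on $\GL(8)$ that appear can have a repeated weight, and the standard purity theorems do not cover them. We treat these by the method of Langlands and Kottwitz, in the form established by Kisin, Shin and Zhu \cite{KSZ}.

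\subsection{Diophantine exponents}
For $g\in J(\R)$, let $\ell(g,r)$ be the least $\ell$ such that $S_J^{[\ell]}$ meets $B(g,r)$.

\begin{corollary}\label{cor:dioph}
For almost every $g\in J(\R)$, as $r\to0$,
\[
\ell(g,r)=\frac d6\log_p\frac1r+O\Big(\log\log\frac1r\Big).
\]
The leading constant is $7/3$ for $G_2$ and $14/3$ for $\SO(8)$.
\end{corollary}

In the language of Ghosh, Gorodnik and Nevo \cite{GGN}, the generic Diophantine exponent of $J(\Z[1/p])$ equals its volume lower bound. Their spectral gap method reaches that bound when the spectrum is tempered, which is not the case here.

We rely on Arthur's classification \cite{A13} and on the stabilization of the twisted trace formula \cite{MW}. The last results needed to make these unconditional appear in the preprints \cite{AGIKMS,HD}. We also use the preprint \cite{KSZ}.

Section~\ref{sec:classical} reviews the case of $\PU(2)$, and Section~\ref{sec:prelim} fixes notation. Growth and navigation are proved in Section~\ref{sec:nav}, and approximation in Section~\ref{sec:approx}. Section~\ref{sec:density} proves Theorem~\ref{thm:density}. In Section~\ref{sec:cover} we deduce the covering property, Theorem~\ref{thm:main} and Corollary~\ref{cor:dioph}. The two difficulties described above are handled in Appendices~\ref{app:triality} and~\ref{app:purity}.

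\section{The classical golden gates}\label{sec:classical}
We briefly describe the rank one construction, since our argument has the same outline. Nothing in this section is used later.

Let $p\equiv1\pmod4$. Up to sign, there are $p+1$ integral quaternions of norm $p$ that are congruent to $1$ modulo $2$. Their images in $\SO(3)$ generate a group acting simply transitively on the vertices of the Bruhat--Tits tree of $\PGL(2,\Q_p)$. Word length is therefore distance in the tree, which gives growth and navigation.

Averaging over the words of length $\ell$ is a Hecke operator. By Deligne's bound, its norm on functions of mean zero is $O(\ell N_\ell^{-1/2})$. Applying it to a bump function and using Chebyshev's inequality gives the covering property \cite{LPS,PS}. Approximation comes from the algorithm of Ross and Selinger \cite{RS}, which represents integers as sums of two squares and whose analysis is heuristic.

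\section{Preliminaries}\label{sec:prelim}
Implied constants may depend on $p$, but never on $\lambda$, $T$ or $\ell$.

\subsection{Octonions}
Let $\Oct$ be the definite octonion algebra over $\Q$, with norm $n$, trace $\tr$ and bilinear form $(x,y)=n(x+y)-n(x)-n(y)$. The order $\Lambda$ contains a standard basis $e_0=1,e_1,\dots,e_7$, in which $n$ is the sum of eight squares. It also contains an element $u_0$ with $n(u_0)=1$ and $\tr(u_0)=-1$.

For $u\in\Oct\otimes\R$ of norm one, put
\[
s_u(x)=x-(x,u)u,\qquad C_u(x)=ux\bar u.
\]
The map $s_u$ is the reflection in $u$. If $\tr(u)=-1$, then $u^3=1$, and $C_u$ is a nontrivial algebra automorphism by Brandt's theorem \cite[Chapter 8]{CS}.

\subsection{Groups over $\Z$}
The group schemes $G$ and $H$ are reductive over $\Z$, split over every $\Z_q$, and of class number one \cite{Gro}. For $J\in\{G,H\}$ we write
\[
L=J(\R),\qquad \Gamma=J(\Z[1/p]),\qquad \Gamma_0=J(\Z),\qquad K=J(\Z_p),\qquad S=S_J .
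\]
The group $\Gamma_0$ is finite, and class number one gives
\begin{equation}\label{eq:cn1}
J(\Q_p)=\Gamma K.
\end{equation}

\subsection{Cocharacters and lengths}
For $g\in H(\Q_p)$, put $|g|=\log_p[\Lambda_p:\Lambda_p\cap g\Lambda_p]$. For $g\in G(\Q_p)$, let $|g|$ be the least $j\geq0$ with $p^jg\Lambda_p\subseteq\Lambda_p$. In both cases $|\cdot|$ is subadditive and $K$-bi-invariant, and $S=\{\gamma\in\Gamma:|\gamma|\leq1\}$. For a cocharacter $\mu$ we abbreviate $|\mu(p)|$ to $|\mu|$.

The dominant cocharacters of $H$ are the $\mu\in\Z^4$ with $\mu_1\geq\mu_2\geq\mu_3\geq|\mu_4|$. For these,
\begin{equation}\label{eq:lenH}
|\mu|=\mu_1+\mu_2+\mu_3+|\mu_4|,\qquad \langle2\rho,\mu\rangle=6\mu_1+4\mu_2+2\mu_3 .
\end{equation}
A cocharacter of $G$ is a pair $(a,b)\in\Z^2$, acting on $\Oct\otimes\Q_p$ with weights $\pm(a+b),\pm a,\pm b,0,0$. It is dominant if $a\geq b\geq0$, and then
\begin{equation}\label{eq:lenG}
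|\mu|=a+b,\qquad \langle2\rho,\mu\rangle=6a+4b .
\end{equation}
Put $\omega=(1,0,0,0)$ for $H$ and $\omega=(1,0)$ for $G$. In both cases $|\omega|=1$ and $\langle\rho,\omega\rangle=3$.

\subsection{Algebraic modular forms}\label{subsec:forms}
We use the embeddings of dual groups
\[
\widehat G=G_2(\CC)\subseteq\widehat H=\SO(8,\CC)\subseteq\GL(8,\CC).
\]
For either group, the nonzero weights of $\CC^8$ form the Weyl orbit of $\omega$.

The infinitesimal character of $V_\lambda$ has eigenvalues $\pm w_1,\dots,\pm w_4$ on $\CC^8$, where $w_1>w_2>w_3>w_4\geq0$ are integers. At most two weights $\lambda$ give the same $w$. For $H$,
\begin{equation}\label{eq:dimH}
\dim V_\lambda\asymp\prod_{i<j}(w_i-w_j)(w_i+w_j).
\end{equation}
For $G$ one has $w=(x+y,x,y,0)$ with $x>y>0$, and
\begin{equation}\label{eq:dimG}
\dim V_\lambda\asymp xy(x+y)(x-y)(x+2y)(2x+y).
\end{equation}
In both cases $\lambda=0$ corresponds to $w=(3,2,1,0)$.

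The space $M_\lambda(J)$ has an orthonormal basis of Hecke eigenforms. Let $\Hk$ be the restricted tensor product of the spherical Hecke algebras of $\GL(8,\Q_q)$ over all primes $q$. A character of $\Hk$ is a family $c=(c_q)$ of semisimple conjugacy classes in $\GL(8,\CC)$, which we call an \emph{eigensystem}. The Satake isomorphism gives an action of $\Hk$ on $M_\lambda(J)$, and $M_\lambda(J)[c]$ denotes the $c$-eigenspace. We define $\theta(c)$ by letting $p^{\theta(c)}$ be the spectral radius of $c_p$.

\section{Growth and navigation}\label{sec:nav}
Both properties follow from \eqref{eq:cn1}, as in \cite{PS,EP}.

\begin{proposition}\label{prop:nav}
For $\ell\geq1$ one has $S^{[\ell]}=\{\gamma\in\Gamma:|\gamma|\leq\ell\}$ and $N_\ell\asymp p^{6\ell}$. A shortest word for $\gamma\in\Gamma$ can be found in polynomial time.
\end{proposition}
\begin{proof}
Subadditivity shows that $|\gamma|\leq\ell$ on $S^{[\ell]}$. Conversely, suppose that $|\gamma|=j\geq2$. Write $\gamma=k\mu(p)k'$ with $k,k'\in K$ and $\mu$ dominant. In both groups $|\mu-\omega|=j-1$. By \eqref{eq:cn1} we have $k\omega(p)=sk''$ with $s\in\Gamma$ and $k''\in K$. Then $s\in S$, and $s^{-1}\gamma=k''(\mu-\omega)(p)k'$ satisfies $|s^{-1}\gamma|=j-1$. By induction $\gamma\in S^{[j]}$.

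This also gives the algorithm. The number $|\gamma|$ is read off from the elementary divisors of the matrix of $\gamma$, and at each step one searches the fixed finite set $S$ for an element that lowers it.

Finally, \eqref{eq:cn1} gives
\[
|\Gamma\cap K\mu(p)K|=|\Gamma_0|\cdot|K\mu(p)K/K|\asymp p^{\langle2\rho,\mu\rangle}.
\]
By \eqref{eq:lenH} and \eqref{eq:lenG}, the sum of these numbers over dominant $\mu$ with $|\mu|\leq\ell$ is comparable to its term $\mu=\ell\omega$, which is $\asymp p^{6\ell}$.
\end{proof}

\section{Approximation}\label{sec:approx}
We reduce approximation in $L$ to approximation on circles. A point on a circle is then approximated with the help of four spare coordinates, a device of Kliuchnikov, Maslov and Mosca \cite{KMM}. An input $g\in L$ is assumed to be available to any requested precision.

Let $X$ be the unit sphere in $\Oct\otimes\R$ if $J=H$, and the unit sphere in the span of $e_1,\dots,e_7$ if $J=G$. A \emph{coordinate circle} is a circle in $X$ spanned by two of the $e_i$.

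\begin{lemma}\label{lem:Phi}
There are coordinate circles $X_1,\dots,X_M$ and a polynomial map $\Phi\colon X^M\to L$ with rational coefficients such that:
\begin{enumerate}
\item $\Phi(X_1\times\dots\times X_M)=L$;
\item if $k\geq1$ and $u\in(X\cap p^{-k}\Lambda)^M$, then $\Phi(u)\in\Gamma$ and $|\Phi(u)|\ll k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Every rotation of the plane spanned by $e_i$ and $e_j$ equals $s_us_{e_i}$ for some $u$ on the corresponding circle. Every element of $\SO(m)$ is a product of $\binom m2$ such rotations, in a fixed sequence of coordinate planes. If $u\in X\cap p^{-k}\Lambda$, then $p^{2k}s_u\Lambda\subseteq\Lambda$. Taking $m=8$ proves the lemma for $H$.

For $G$, take $m=7$. We obtain a polynomial map $R\colon X^{21}\to\SO(7)$, where $\SO(7)$ is the stabilizer of $1$, and $R$ is onto on a product of coordinate circles. The element $R(u)u_0$ has norm $1$ and trace $-1$, and every such element arises. Hence $u\mapsto C_{R(u)u_0}$ maps this product of circles onto a nontrivial conjugacy class $\mathcal C$ of $L$. Since $L$ is compact, connected and simple, $\mathcal C^t=L$ for some $t$. Let $\Phi$ be the product of $t$ copies of this map. Property (2) holds because $\Lambda$ is closed under multiplication and conjugation.
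\end{proof}

\begin{proposition}\label{prop:approx}
Given $g\in L$ and $0<r<1/2$, one can find $\gamma\in\Gamma\cap B(g,r)$ with $|\gamma|\ll\log(1/r)$, in expected time polynomial in $\log(1/r)$. Moreover, $S$ has the approximation property.
\end{proposition}
\begin{proof}
Choose $k\ll\log(1/r)$ so that $p^{-k/2}$ is less than a small constant times $r$. Choose a rational matrix $g'$ within $p^{-k}$ of $g$. The set
\[
\{u\in X_1\times\dots\times X_M:\|\Phi(u)-g'\|\leq p^{-k}\}
\]
is nonempty. It is defined by boundedly many polynomials of bounded degree in boundedly many variables, with coefficients of $O(k)$ bits. A point $u$ of it can therefore be computed to precision $p^{-k}$ in time polynomial in $k$ \cite[Chapter 13]{BPR}.

Let $xe_i+ye_j$ be a component of $u$. Rounding toward zero gives integers $a=p^kx+O(1)$ and $b=p^ky+O(1)$ with $a^2+b^2\leq p^{2k}$. Then $m=p^{2k}-a^2-b^2$ is $O(p^k)$. Write $m$ as a sum of four squares, which can be done unconditionally in expected polynomial time \cite{PT}. Place the four integers in four of the coordinates $e_1,\dots,e_7$ other than $e_i$ and $e_j$. Together with $ae_i+be_j$, they form a vector $v\in\Lambda$ of norm $p^{2k}$. The point $p^{-k}v$ lies in $X$, within $O(p^{-k/2})$ of $xe_i+ye_j$.

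Replace each component of $u$ in this way and apply $\Phi$. Since $\Phi$ is Lipschitz on $X^M$, Lemma~\ref{lem:Phi} gives the first assertion.

Now suppose that $B(g,r)$ contains some $\gamma\in S^{[\ell]}$. In a basis of $\Lambda$, the matrix $p^\ell\gamma$ is integral. If $r<\delta p^{-\ell}$ for a suitable constant $\delta>0$, we recover $\gamma$ by rounding the entries of $p^\ell g$. Otherwise $\log(1/r)\ll\ell$, and the first assertion produces a point of $B(g,r)\cap S^{[C\ell]}$.
\end{proof}

\section{The density theorem}\label{sec:density}
We now prove Theorem~\ref{thm:density}, first for $H$ and then for $G$.

\subsection{The group $\SO(8)$}
By the \emph{weights} of an automorphic representation of $\GL(n)$ we mean the eigenvalues of its infinitesimal character. The symbol $\pi[m]$ has Satake parameters
\[
c_q(\pi)\otimes\mathrm{diag}(q^{(m-1)/2},q^{(m-3)/2},\dots,q^{(1-m)/2}).
\]
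Its weights are the numbers $z+\frac{m-1}2,\dots,z-\frac{m-1}2$, where $z$ runs over the weights of $\pi$. We write $[m]$ when $\pi$ is the trivial character.

\begin{theorem}[{\cite{A13,Tai}; see \cite[Chapter 8]{CL}}]\label{thm:arthur}
Suppose $M_\lambda(H)[c]\neq0$. Then this space has dimension at most $2$, and $c$ is the eigensystem of a formal sum $\psi=\bigoplus_i\pi_i[m_i]$ with weights $\pm w_1,\dots,\pm w_4$. Each $\pi_i$ is a self-dual cuspidal representation of some $\PGL(n_i)$, unramified at all primes. It is symplectic if $m_i$ is even and orthogonal if $m_i$ is odd. The pairs $(\pi_i,m_i)$ are distinct.
\end{theorem}

Write $\mathsf s_n$ for a symplectic and $\mathsf o_n$ for an orthogonal constituent on $\PGL(n)$. The constituents of small degree are identified in \cite[Chapter 4]{CR}:
\begin{itemize}
\item there is no $\mathsf o_2$;
\item an $\mathsf s_2$ is given by an elliptic cuspidal eigenform of level one, an $\mathsf o_3$ is the symmetric square of such a form, and an $\mathsf o_4$ is the tensor product of two of them;
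\item an $\mathsf s_4$ or an $\mathsf o_5$ is the spin or standard transfer of a vector-valued Siegel cuspidal eigenform of genus two and level one.
\end{itemize}
In weights of size $O(T)$, these spaces of elliptic and Siegel cusp forms have dimensions $O(T)$ and $O(T^4)$. Summing over the weights, the number of constituents with weights of size $O(T)$ is
\begin{equation}\label{eq:counts}
O(T^2)\ \text{ for }\mathsf s_2,\mathsf o_3,\qquad O(T^4)\ \text{ for }\mathsf o_4,\qquad O(T^6)\ \text{ for }\mathsf s_4,\mathsf o_5 .
\end{equation}

\begin{lemma}\label{lem:tempered}
In Theorem~\ref{thm:arthur}, every $\pi_i$ is tempered at $p$. Hence $\theta(c)=\frac12(\max_im_i-1)$.
\end{lemma}
\begin{proof}
If the weights of $\pi_i$ are distinct, this is the Ramanujan conjecture for regular algebraic essentially self-dual cusp forms \cite{Clo13,Car}. Otherwise $m_i=1$ and the weight $0$ occurs twice in $\pi_i$, so $n_i$ is even. The case $n_i=2$ does not occur. Neither does $n_i=6$, since the rest of $\psi$ would have to be $\mathsf o_2$ or $[1]\oplus[1]$. If $n_i=4$, apply Deligne's bound to the two elliptic eigenforms. If $n_i=8$, apply Theorem~\ref{thm:purity}.
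\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density} for $H$]
We list the $\psi$ in which some $m_i$ exceeds $1$. The sum $[7]\oplus[1]$ has $\lambda=0$. The sum $[5]\oplus[3]$ has the weight $1$ twice, so it does not occur. The remaining possibilities are these.
\[
\begin{array}{c|l|c|c|c}
 &\psi&\theta&\text{number of }\psi&\dim V_\lambda\\ \hline
1&\mathsf s_2[2]\oplus\mathsf o_4&1/2&T^4\cdot T^2&T^{11}\\
2&\mathsf s_2[2]\oplus\mathsf o_3\oplus[1]&1/2&T^2\cdot T^2&T^{11}\\
3&\mathsf s_2[2]\oplus\mathsf s_2'[2]&1/2&T^2\cdot T^2&T^{10}\\
4&\mathsf s_4[2]&1/2&T^6&T^{10}\\
5&[3]\oplus\mathsf o_5&1&T^6&T^{10}\\
6&[3]\oplus\mathsf o_4\oplus[1]&1&T^4&T^{10}\\
7&[3]\oplus\mathsf s_2[2]\oplus[1]&1&T^2&T^{9}\\
8&\mathsf s_2[4]&3/2&T^2&T^{6}\\
9&[5]\oplus\mathsf o_3&2&T^2&T^{6}
\end{array}
\]
The last two columns are upper bounds, up to constants, for $|\lambda|\leq T$. The first of them comes from \eqref{eq:counts}. The second comes from counting the bounded factors among the twelve in \eqref{eq:dimH}. A summand $\mathsf s_2[2]$ forces one bounded factor. A summand $\mathsf s_4[2]$ or $[3]$ forces two. A summand $\mathsf s_2[4]$ or $[5]$ forces six.

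Each $\psi$ determines $w$, and so contributes at most $4$ to $\sum_\lambda\dim M_\lambda(H)$. Multiplying the last two columns gives the stated bounds.
\end{proof}

\subsection{The group $G_2$}
Let $\lambda$ be a weight of $G$, and let $\tilde\lambda$ be the weight of $H$ with the same $w=(x+y,x,y,0)$. Let $\mathcal E_\lambda$ be the set of pairs $(\tau_1,\tau_2)$ of representations of $\PGL(2)$, each trivial or generated by an elliptic cuspidal eigenform of level one, such that
\begin{equation}\label{eq:endo}
(\tau_1\otimes\tau_2)\oplus\Sym^2\tau_2\oplus1
\end{equation}
has weights $\pm w_i$. Write $c(\tau_1,\tau_2)$ for the eigensystem of \eqref{eq:endo}. The next result is proved in Appendix~\ref{app:triality}.

\begin{theorem}\label{thm:triality}
For every weight $\lambda$ of $G$ and every eigensystem $c$,
\[
\dim M_\lambda(G)[c]\ll\dim M_{\tilde\lambda}(H)[c]+\#\{(\tau_1,\tau_2)\in\mathcal E_\lambda:c(\tau_1,\tau_2)=c\},
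\]
with an absolute implied constant.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:density} for $G$]
Suppose that $\lambda\neq0$, that $M_\lambda(G)[c]\neq0$ and that $\theta(c)>0$. By Theorem~\ref{thm:triality}, $c$ comes from the table above or from $\mathcal E_\lambda$.

Since $c_p\in G_2(\CC)$, its eigenvalues have absolute values $p^{\pm(s+t)},p^{\pm s},p^{\pm t},1,1$ for some real $s,t$. By Lemma~\ref{lem:tempered}, only rows 1, 2 and 7 of the table have this form. For a pair in $\mathcal E_\lambda$, Deligne's bound shows that $\tau_1$ or $\tau_2$ is trivial. They are not both trivial, because the $w_i$ are distinct. If $\tau_1$ is trivial, then \eqref{eq:endo} has the form of row 2. If $\tau_2$ is trivial, it has the form of row 7.

Thus $\theta(c)\in\{1/2,1\}$, and in every case two of the $w_i$ differ by $1$. This means that $y=1$ or $x-y=1$. There are $O(T)$ such $\lambda$ with $|\lambda|\leq T$, and $\dim V_\lambda\ll T^5$ for each of them by \eqref{eq:dimG}. The trivial bound $\dim M_\lambda(G)\leq\dim V_\lambda$ now gives $D^G_{1/2}(T)\ll T^{11}$.

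If $\theta(c)=1$, then $c$ has the form of row 7. For fixed $\lambda$, it is determined by an elliptic eigenform of one prescribed weight, so there are $O(T)$ choices. Theorems~\ref{thm:arthur} and~\ref{thm:triality} give $\dim M^1_\lambda(G)\ll T$. Therefore $D^G_1(T)\ll T^7$.
\end{proof}

\section{Covering}\label{sec:cover}
It remains to pass from Theorem~\ref{thm:density} to the covering property. We use only the subset
\[
\Omega_\ell=\Gamma\cap K\omega(p)^\ell K\subseteq S^{[\ell]}.
\]
Let $A_\ell$ be the average of the elements of $\Omega_\ell$, acting in any representation of $L$. Since $\Omega_\ell$ is $\Gamma_0$-bi-invariant, $A_\ell$ kills the orthogonal complement of $M_\lambda(J)$ in $V_\lambda$. On $M_\lambda(J)$ it is the Hecke operator of $K\omega(p)^\ell K$, divided by its degree.

\begin{lemma}\label{lem:sph}
The eigenvalues of $A_\ell$ on $M^\theta_\lambda(J)$ are $O(\ell^{12}p^{-(3-\theta)\ell})$.
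\end{lemma}
\begin{proof}
On an eigenform with Satake parameter $t$, the eigenvalue is the zonal spherical function of $t$ evaluated at $\omega(p)^\ell$. The Iwasawa projection of $K\omega(p)^\ell K$ consists of cocharacters $\nu$ in the convex hull of the Weyl orbit of $\ell\omega$, and $|\nu(t)|\leq p^{\ell\theta}$ for these. The integral formula for the spherical function therefore bounds the eigenvalue by $p^{\ell\theta}\,\Xi(\omega(p)^\ell)$, where $\Xi$ is Harish-Chandra's function. There are at most $12$ positive roots, so Macdonald's formula \cite{Mac} gives $\Xi(\omega(p)^\ell)\ll\ell^{12}p^{-\ell\langle\rho,\omega\rangle}$.
\end{proof}

\begin{proposition}\label{prop:cover}
Fix $c>0$ and define $T$ by $T^d=p^{6\ell}\ell^{-c}$. The set of points of $L$ at distance at least $1/T$ from $\Omega_\ell$ has measure $O(\ell^{24-c})$.
\end{proposition}
\begin{proof}
We may assume that $\ell$ is large. Rescale a radial bump function in exponential coordinates to obtain a smooth class function $f$ on $L$, supported in $B(1,1/T)$, with $\int f=1$ and $\|\Delta^jf\|_1\ll_jT^{2j}$. It acts on $V_\lambda$ by a scalar $\hat f(\lambda)$, and integration by parts gives $\hat f(\lambda)\ll_j(1+|\lambda|/T)^{-j}$.

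Put $F(g)=|\Omega_\ell|^{-1}\sum_{\gamma\in\Omega_\ell}f(\gamma^{-1}g)$. This function vanishes on the set in question, whose measure is therefore at most $\|F-1\|_2^2$. By the Plancherel formula,
\[
\|F-1\|_2^2=\sum_{\lambda\neq0}\dim V_\lambda\,|\hat f(\lambda)|^2\,\|A_\ell|_{V_\lambda}\|_{\mathrm{HS}}^2 .
\]
Let $a_0=d$, and for $\theta>0$ let $a_\theta$ be the exponent in Theorem~\ref{thm:density}. Lemma~\ref{lem:sph} and a dyadic decomposition in $|\lambda|$ give
\[
\|F-1\|_2^2\ll\ell^{24}\sum_\theta T^{a_\theta}\,(p^{6\ell})^{-(1-\theta/3)} .
\]
The sum is finite, and its term $\theta=0$ contributes $\ell^{24-c}$. For $\theta>0$ we have $a_\theta<d(1-\theta/3)$ and $T^d\leq p^{6\ell}$, so the other terms decay exponentially in $\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Growth and navigation are Proposition~\ref{prop:nav}, and approximation is Proposition~\ref{prop:approx}. A ball of radius $1/T$ has volume $\asymp T^{-d}$, and $N_\ell\asymp p^{6\ell}$. Given $c>24$, apply Proposition~\ref{prop:cover} with any exponent strictly between $24$ and $c$. This gives the covering property.
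\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dioph}]
Let $r_\ell(g)$ be the distance from $g$ to $S^{[\ell]}$. By Proposition~\ref{prop:cover}, the set where $r_\ell^d\geq\ell^{26}p^{-6\ell}$ has measure $O(\ell^{-2})$. By the union bound, so does the set where $r_\ell^d\leq\ell^{-2}p^{-6\ell}$. The Borel--Cantelli lemma gives $d\log_p(1/r_\ell(g))=6\ell+O(\log\ell)$ for almost every $g$. Inverting this relation proves the corollary.
\end{proof}

\appendix
\section{Triality}\label{app:triality}
This appendix proves Theorem~\ref{thm:triality}.

\subsection{The twisted trace}
The group $\Spin(\Lambda)$ consists of the triples $(g_1,g_2,g_3)\in H^3$ that preserve the trilinear form $\tr(x_1(x_2x_3))$; see \cite[Chapter 3]{SV}. Cyclic permutation of the $g_i$ is an automorphism $\sigma$ of order three, defined over $\Z$, whose fixed group is $G$. It descends to the adjoint group $\bar H$. This group also has class number one, and pullback identifies its level one forms with those of $H$, compatibly with $\Hk$ \cite[\S\S4.1, 5.4]{CL}.

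The Dynkin labels of $w=(x+y,x,y,0)$ are $x-y$ at the central node and $y$ at each outer node. Hence $\tilde\lambda$ is $\sigma$-invariant, and $V_{\tilde\lambda}$ extends to a unitary representation of $\bar H(\R)\rtimes\langle\sigma\rangle$ in which $\sigma$ fixes a highest weight vector. In particular, $\sigma$ acts unitarily on $M_{\tilde\lambda}(H)$.

Let $U$ be the centralizer in $\bar H(\R)$ of a maximal torus of $G(\R)$. Then $U$ is a $\sigma$-stable maximal torus, and $U/(1-\sigma)U$ is a compact maximal torus of a group of type $G_2$. Write $\mathrm N$ for the quotient map. Jantzen's twisted character formula \cite{Jan} states that
\begin{equation}\label{eq:jantzen}
\tr(u\sigma\mid V_{\tilde\lambda})=\tr(\mathrm Nu\mid V_\lambda),\qquad u\in U.
\end{equation}
Likewise, the twisted Weyl discriminant of $u\sigma$ is the Weyl discriminant of $\mathrm Nu$.

\begin{proposition}\label{prop:identity}
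There are numbers $\kappa_\lambda$ and $b_\lambda(\tau_1,\tau_2)$, bounded by an absolute constant, such that for every $h\in\Hk$,
\[
\tr(h\mid M_\lambda(G))=\kappa_\lambda\tr(h\sigma\mid M_{\tilde\lambda}(H))+\sum_{(\tau_1,\tau_2)\in\mathcal E_\lambda}b_\lambda(\tau_1,\tau_2)\,c(\tau_1,\tau_2)(h).
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:triality}]
Let $P_c$ be the orthogonal projection onto $M_{\tilde\lambda}(H)[c]$. Then
\[
\tr(h\sigma\mid M_{\tilde\lambda}(H))=\sum_cc(h)\tr(P_c\sigma),
\]
and $|\tr(P_c\sigma)|\leq\dim M_{\tilde\lambda}(H)[c]$. Distinct characters of $\Hk$ are linearly independent, so we may compare the coefficients of $c$ in Proposition~\ref{prop:identity}.
\end{proof}

\subsection{Comparison of trace formulas}
We use three general results.
\begin{enumerate}
\item The discrete part of the trace formula, ordinary or twisted, equals $\sum_E\iota_ES^E_{\mathrm{disc}}(f^E)$. Here $E$ runs over the elliptic endoscopic data, $\iota_E>0$, the distribution $S^E_{\mathrm{disc}}$ is stable, and $f^E$ is a transfer of $f$ \cite{A03,MW}.
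\item At every prime, the transfer of a spherical function to an unramified datum is given by the Satake isomorphism \cite{Hal,LMW}. Its transfer to a ramified datum is zero.
\item Transfer exists at the real place and respects infinitesimal characters \cite{She,MW}.
\end{enumerate}
The elliptic endoscopic groups of $G$ are the split groups $G_2$, $\SO(4)$ and $\PGL(3)$. Those of $(\bar H,\sigma)$ are the split groups $G_2$, $\SO(4)$ and $\SL(3)$; see \cite{Gan}. In the twisted case the first two dual groups embed through $G_2(\CC)=\Spin(8,\CC)^\sigma$. In both cases $\SO(4,\CC)$ acts on $\CC^8$ as in \eqref{eq:endo}.

\begin{proof}[Proof of Proposition~\ref{prop:identity}]
Both $G$ and $\bar H$ are anisotropic. The two traces in the proposition are therefore the full trace formula of $G$ and the full twisted trace formula of $\bar H$. The test functions are $f_\infty\otimes h$, where $f_\infty$ is the conjugate of the character of $V_\lambda$, respectively of the twisted character of $V_{\tilde\lambda}$. We apply (1) to both and examine each endoscopic group.

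Both real groups are compact. Hence the regular stable orbital integrals of every $f_\infty^E$ are supported on compact maximal tori. The groups $\PGL(3,\R)$ and $\SL(3,\R)$ have no such tori, so they contribute nothing.

For $E=G_2$ the transfer factors are nonzero constants, independent of $\lambda$. By \eqref{eq:jantzen}, the stable orbital integrals of both transfers are fixed nonzero multiples of the conjugate character of $V_\lambda$ on the compact torus. By (2), the transfers at the finite places agree. The two $G_2$ terms are thus proportional, by a constant whose absolute value does not depend on $\lambda$. We choose $\kappa_\lambda$ so that they cancel.

Let $E=\SO(4)$. Normalize orbital integrals by the square root of the Weyl discriminant, so that the transfer factors have constant absolute value. By the Weyl character formula and \eqref{eq:jantzen}, the normalized stable orbital integrals of $f_\infty^E$ are bounded independently of $\lambda$. By (3), they are those of a linear combination of Euler--Poincar\'e functions, one for each infinitesimal character of $E$ lying over that of $V_\lambda$. There are at most three of these. Orthogonality of characters on the compact torus shows that the coefficients are bounded.

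A proper elliptic endoscopic datum of $\SO(4)$ is nonsplit, and so is ramified at some prime. By (1) and (2), $S^{E}_{\mathrm{disc}}(f^E)$ is the discrete part of the trace formula of $E$. As the infinitesimal character is regular, this is the trace of $f^E$ on $L^2_{\mathrm{disc}}(E(\Z)\backslash E(\R))$. The isogeny $E\to\PGL(2)^2$ identifies $E(\Z)\backslash E(\R)$ with $(\PGL(2,\Z)\backslash\PGL(2,\R))^2$, compatibly with Hecke operators. An Euler--Poincar\'e function detects only the pairs $(\tau_1,\tau_2)$ in which each factor is trivial or holomorphic of the prescribed weight, and it has bounded trace on each pair. The two $\SO(4)$ terms therefore combine into the sum over $\mathcal E_\lambda$.
\end{proof}

\section{Temperedness with a repeated weight}\label{app:purity}
Here we supply the last case of Lemma~\ref{lem:tempered}.

\begin{theorem}\label{thm:purity}
Let $\pi$ be an orthogonal self-dual cuspidal representation of $\PGL(8)$ over $\Q$, unramified at all primes. Suppose that its weights are $\pm w_1,\pm w_2,\pm w_3,0,0$, with integers $w_1>w_2>w_3>0$. Then $\pi$ is tempered at every odd prime $p$.
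\end{theorem}

Choose a cyclic cubic field $F$ in which $p$ splits. The base change $\pi_F$ is cuspidal because $3\nmid8$ \cite{AC}. It is orthogonal with trivial central character, so it is a simple generic parameter $\psi$ for split $\SO(8)$ over $F$.

By Clozel's purity lemma \cite[Lemme 4.9]{Clo90}, the parameter of $\pi_\infty$ is the sum of three irreducible two-dimensional representations, each of determinant $\mathrm{sgn}$, and two characters in $\{1,\mathrm{sgn}\}$. Its determinant is trivial, so the two characters are distinct. Hence at each real place $\psi$ is a discrete series parameter, with the infinitesimal character of the representation $V_\lambda$ for which $w=(w_1,w_2,w_3,0)$.

Let $W$ be the eight-dimensional quadratic space over $F$ which has trivial discriminant, is split at every finite place, and has signatures $(6,2)$, $(6,2)$ and $(8,0)$. It exists because its Clifford invariant is nontrivial at exactly two places. The anisotropic group $\mathrm{Res}_{F/\Q}\SO(W)$ has a Shimura datum of abelian type and dimension $12$, whose reflex field lies in $F$. Take the level to be hyperspecial away from $2$ and a deep principal congruence subgroup above $2$.

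Let $\mathrm H^i$ be the $2$-adic cohomology of the Shimura variety with coefficients in $V_\lambda^{\boxtimes3}$, and fix an isomorphism $\overline\Q_2\simeq\CC$. Let $\mathrm{Fr}$ be a geometric Frobenius element above $p$. The canonical integral model at $p$ is smooth and proper. The coefficient sheaf is pure of weight $0$, since the group is semisimple and the adjoint local system is, after a finite cover, a summand of the endomorphisms of the Tate module of an abelian scheme. By Deligne's theorem, the eigenvalues of $\mathrm{Fr}$ on $\mathrm H^i$ have absolute value $p^{i/2}$.

We need the following case of the formula conjectured by Kottwitz \cite{Kot90}.

\begin{theorem}[\cite{KSZ}]\label{thm:ksz}
Let $h$ be a Hecke operator away from $p$. For all sufficiently large $m$,
\[
\sum_i(-1)^i\tr(\mathrm{Fr}^mh\mid\mathrm H^i)=\sum_E\iota_E\,ST^E_{\mathrm{ell}}(f^E_\infty\otimes f^E_{p,m}\otimes h^E).
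\]
Here $E$ runs over the elliptic endoscopic data, $ST^E_{\mathrm{ell}}$ is the elliptic part of the stable trace formula, and $h^E$ is a transfer of $h$. The function $f^E_\infty$ is a linear combination of Euler--Poincar\'e functions, independent of $m$ and $h$. The function $f^E_{p,m}$ is spherical, and is zero if $E$ is ramified above $p$.

When $E$ is split $\SO(8)$, the function $f_\infty^E$ is a nonzero multiple of the Euler--Poincar\'e function of the coefficient system. The Satake transform of $f^E_{p,m}$ is then $(t_1,t_2,t_3)\mapsto p^{6m}\tr(t_1^m)\tr(t_2^m)$, for a suitable ordering of the places above $p$.
\end{theorem}
Every endoscopic datum of $\SO(W)$ has an $L$-embedding, so we have omitted the auxiliary central extensions used in \cite{KSZ}.

\begin{lemma}\label{lem:simple}
Let $E$ be a product of quasi-split even special orthogonal groups over $F$ with anisotropic center. If $f_\infty$ is a linear combination of Euler--Poincar\'e functions, then $ST^E_{\mathrm{ell}}(f)=S^E_{\mathrm{disc}}(f)$.
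\end{lemma}
\begin{proof}
Since $F\neq\Q$, no proper Levi subgroup of $\mathrm{Res}_{F/\Q}E$ has a real maximal torus that is compact modulo its $\Q$-split center. Arthur's formula \cite[Theorem 6.1]{A89} therefore says that the discrete part of the trace formula of $E$ at $f$ equals the elliptic part.

Stabilize the discrete part by \cite{A03} and the elliptic part by \cite{Kot86,Lab}. The two expansions have the same coefficients and the same transfers. At the real places these transfers are again linear combinations of Euler--Poincar\'e functions. By induction on $\dim E$ the proper endoscopic terms agree, and hence so do the principal terms.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:purity}]
Let $h$ lie in the spherical Hecke algebra of $\GL(8)$ over $F$ away from $2p$. By Lemma~\ref{lem:simple}, we may replace $ST^E_{\mathrm{ell}}$ by $S^E_{\mathrm{disc}}$ in Theorem~\ref{thm:ksz}. Only data unramified outside $2$ contribute, and their levels and infinitesimal characters are fixed. Thus the two sides involve a finite set of eigensystems, independent of $h$ and $m$.

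Choose $h$ to take the value $1$ on the eigensystem of $\pi_F$ and $0$ on all the others. The Hecke action on $\mathrm H^i$ is semisimple by Matsushima's formula. So $h$ acts as the projection onto a Frobenius-stable subspace $\mathrm H^i[\psi]$.

For a proper endoscopic group, every eigensystem in $S^E_{\mathrm{disc}}$ comes from a noncuspidal isobaric representation of $\GL(8)$ \cite[\S3.4]{A13}. It differs from that of $\pi_F$ by \cite{JS}, so these terms vanish.

For split $\SO(8)$, our test function is invariant under the outer automorphism at each place. The stable multiplicity formula \cite[Theorem 4.1.2]{A13} expresses this term as a nonzero constant times the product of the local stable characters of $\psi$. The factors at the real places are nonzero, because $\psi$ is a discrete series parameter there with the right infinitesimal character. The factors above $2$ are positive, because $\psi$ is unramified there. If $\alpha_1,\dots,\alpha_8$ are the Satake eigenvalues of $\pi$ at $p$, we obtain
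\[
\sum_i(-1)^i\tr(\mathrm{Fr}^m\mid\mathrm H^i[\psi])=C\sum_{j,k}(p^6\alpha_j\alpha_k)^m
\]
for all large $m$, with $C\neq0$ independent of $m$.

Eigenvalues in different degrees have different absolute values, so there is no cancellation on the left. Each number $p^6\alpha_j\alpha_k$ is therefore an eigenvalue of $\mathrm{Fr}$ in some degree $i$, and $(-1)^iC>0$ for that $i$. By self-duality $p^6$ is one of these numbers, and it occurs in degree $12$. Hence every degree that occurs is even.

Taking $j=k$ now gives $|\alpha_j|^2\in p^{\Z}$. On the other hand, $p^{-1}<|\alpha_j|^2<p$ by \cite{JS}. We conclude that $|\alpha_j|=1$.
\end{proof}

\begin{thebibliography}{AGIKMS}

\bibitem[A89]{A89} J. Arthur, \emph{The $L^2$-Lefschetz numbers of Hecke operators}, Invent. Math. \textbf{97} (1989).

\bibitem[A03]{A03} J. Arthur, \emph{A stable trace formula III. Proof of the main theorems}, Ann. of Math. \textbf{158} (2003).

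\bibitem[A13]{A13} J. Arthur, \emph{The endoscopic classification of representations: orthogonal and symplectic groups}, AMS Colloq. Publ. \textbf{61}, 2013.

\bibitem[AC]{AC} J. Arthur and L. Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Stud. \textbf{120}, 1989.

\bibitem[AGIKMS]{AGIKMS} H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'inguez and S. W. Shin, \emph{Local intertwining relations and co-tempered $A$-parameters of classical groups}, arXiv:2410.13504.

\bibitem[BPR]{BPR} S. Basu, R. Pollack and M.-F. Roy, \emph{Algorithms in real algebraic geometry}, second edition, Springer, 2006.

\bibitem[Car]{Car} A. Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. \textbf{161} (2012).

\bibitem[CL]{CL} G. Chenevier and J. Lannes, \emph{Automorphic forms and even unimodular lattices}, Springer, 2019.

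\bibitem[CR]{CR} G. Chenevier and D. Renard, \emph{Level one algebraic cusp forms of classical groups of small rank}, Mem. Amer. Math. Soc. \textbf{237} (2015).

\bibitem[Clo90]{Clo90} L. Clozel, \emph{Motifs et formes automorphes: applications du principe de fonctorialit\'e}, in Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press, 1990.

\bibitem[Clo13]{Clo13} L. Clozel, \emph{Purity reigns supreme}, Int. Math. Res. Not. (2013).

\bibitem[CS]{CS} J. H. Conway and D. A. Smith, \emph{On quaternions and octonions}, A K Peters, 2003.

\bibitem[DEP]{DEP} R. Dalal, S. Evra and O. Parzanchevski, \emph{Multi-qubit golden gates}, preprint, 2025.

\bibitem[EP]{EP} S. Evra and O. Parzanchevski, \emph{Ramanujan complexes and golden gates in $PU(3)$}, Geom. Funct. Anal. \textbf{32} (2022).

\bibitem[Gan]{Gan} W. T. Gan, \emph{Triality and adjoint lifting for $GL(3)$}, preprint, 2025.

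\bibitem[GGN]{GGN} A. Ghosh, A. Gorodnik and A. Nevo, \emph{Diophantine approximation and automorphic spectrum}, Int. Math. Res. Not. (2013).

\bibitem[Gro]{Gro} B. H. Gross, \emph{Groups over $\Z$}, Invent. Math. \textbf{124} (1996).

\bibitem[Hal]{Hal} T. Hales, \emph{On the fundamental lemma for standard endoscopy: reduction to unit elements}, Canad. J. Math. \textbf{47} (1995).

\bibitem[HD]{HD} C. Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.

\bibitem[JS]{JS} H. Jacquet and J. Shalika, \emph{On Euler products and the classification of automorphic representations I, II}, Amer. J. Math. \textbf{103} (1981).

\bibitem[Jan]{Jan} J. C. Jantzen, \emph{Darstellungen halbeinfacher algebraischer Gruppen und zugeordnete kontravariante Formen}, Bonner Math. Schriften \textbf{67} (1973).

\bibitem[KSZ]{KSZ} M. Kisin, S. W. Shin and Y. Zhu, \emph{The stable trace formula for Shimura varieties of abelian type}, arXiv:2110.05381.

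\bibitem[KMM]{KMM} V. Kliuchnikov, D. Maslov and M. Mosca, \emph{Asymptotically optimal approximation of single qubit unitaries by Clifford and $T$ circuits using a constant number of ancillary qubits}, Phys. Rev. Lett. \textbf{110} (2013).

\bibitem[Kot86]{Kot86} R. Kottwitz, \emph{Stable trace formula: elliptic singular terms}, Math. Ann. \textbf{275} (1986).

\bibitem[Kot90]{Kot90} R. Kottwitz, \emph{Shimura varieties and $\lambda$-adic representations}, in Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press, 1990.

\bibitem[Lab]{Lab} J.-P. Labesse, \emph{Stable twisted trace formula: elliptic terms}, J. Inst. Math. Jussieu \textbf{3} (2004).

\bibitem[LMW]{LMW} B. Lemaire, C. M{\oe}glin and J.-L. Waldspurger, \emph{Le lemme fondamental pour l'endoscopie tordue: r\'eductions}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{51} (2018).

\bibitem[LPS]{LPS} A. Lubotzky, R. Phillips and P. Sarnak, \emph{Hecke operators and distributing points on the sphere I}, Comm. Pure Appl. Math. \textbf{39} (1986).

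\bibitem[Mac]{Mac} I. G. Macdonald, \emph{Spherical functions on a group of $p$-adic type}, Ramanujan Institute, Madras, 1971.

\bibitem[MW]{MW} C. M{\oe}glin and J.-L. Waldspurger, \emph{Stabilisation de la formule des traces tordue}, Progr. Math. \textbf{316}, \textbf{317}, Birkh\"auser, 2016.

\bibitem[PS]{PS} O. Parzanchevski and P. Sarnak, \emph{Super-golden-gates for $PU(2)$}, Adv. Math. \textbf{327} (2018).

\bibitem[PT]{PT} P. Pollack and E. Trevi\~no, \emph{Finding the four squares in Lagrange's theorem}, Integers \textbf{18A} (2018).

\bibitem[RS]{RS} N. J. Ross and P. Selinger, \emph{Optimal ancilla-free Clifford$+T$ approximation of $z$-rotations}, Quantum Inf. Comput. \textbf{16} (2016).

\bibitem[Sar]{Sar} P. Sarnak, \emph{Letter to Scott Aaronson and Andy Pollington on the Solovay--Kitaev theorem and golden gates}, 2015.

\bibitem[SX]{SX} P. Sarnak and X. Xue, \emph{Bounds for multiplicities of automorphic representations}, Duke Math. J. \textbf{64} (1991).

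\bibitem[She]{She} D. Shelstad, \emph{On geometric transfer in real twisted endoscopy}, Ann. of Math. \textbf{176} (2012).

\bibitem[SV]{SV} T. A. Springer and F. D. Veldkamp, \emph{Octonions, Jordan algebras and exceptional groups}, Springer, 2000.

\bibitem[Ta\"i]{Tai} O. Ta\"ibi, \emph{Arthur's multiplicity formula for certain inner forms of special orthogonal and symplectic groups}, J. Eur. Math. Soc. \textbf{21} (2019).

\bibitem[TET]{TET} \emph{Twisted endoscopy and triality}, arXiv:2612.41383.

\end{thebibliography}
\end{document}
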